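\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\logit}{logit}
\DeclareMathOperator{\tr}{tr}

\title[Precise large deviations beyond replica symmetry]{Subgraph counts in dense random graphs:\\ precise large deviations beyond replica symmetry}
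\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the probability that the number of copies of a fixed graph in $G(n,p)$ exceeds its mean by a fixed factor, with $p$ fixed. We look for an equivalent of this probability, and not only of its logarithm, without assuming that the conditioned graph is homogeneous. At every level of deviation, we show that it is equivalent to the partition function of a one-dimensional mean-field gas. Consequently, the error in the Chatterjee--Varadhan formula is $O(n\log n)$, and this order is attained.\medskip

When the variational problem has a unique non-degenerate solution, with $q$ blocks of relative sizes $\mu$, we obtain the closed formula $\Theta(n\mu)\,n^{-(q+1)/2}\exp(-n^2I_*+n\Lambda)$, where $\Lambda$ is explicit and $\Theta$ is a theta function. For regular subgraphs, we work out what happens on the Lubetzky--Zhao boundary, at its critical point, and in two regions of the symmetry-breaking phase.
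\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Upper tails of subgraph counts}
Let $H$ be a graph with $v$ vertices and $\ell$ edges, with no isolated vertex and with at least one vertex of degree $2$ or more. Fix $p\in(0,1)$, and denote by $X_n$ the number of injective homomorphisms from $H$ to $G(n,p)$. Its mean is $p^\ell n^{\downarrow v}$, where $n^{\downarrow v}=n(n-1)\cdots(n-v+1)$. Our object is
$$P_n=\proba[X_n\geq \tau\, n^{\downarrow v}],\qquad \tau\in(p^\ell,1)\text{ fixed}.$$

F\'eray, M\'eliot and Nikeghbali \cite{FMN13} developed mod-$\phi$ convergence as a way to extend the Bahadur--Rao theorem \cite{BR60} to dependent variables. For subgraph counts, they obtain an equivalent of the tail when $\tau-p^\ell=o(n^{-1/2})$. They point out that fixed values of $\tau$ are beyond the reach of their method.

The logarithm of $P_n$ is described by graphons, for which we refer to \cite{Lov12}. Write $t(W)$ for the homomorphism density of $H$ in a graphon $W$, and
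$$J(x)=x\log\frac xp+(1-x)\log\frac{1-x}{1-p},\qquad I(W)=\frac12\iint J(W).$$

\begin{definition}
An \emph{optimizer} is a graphon that minimizes $I$ under the constraint $t(W)\geq\tau$. The minimum is denoted $I_*$.
\end{definition}

Chatterjee and Varadhan \cite{CV11} (see also \cite[Theorem 2.7]{LZ15}) proved that $\log P_n=-n^2I_*+o(n^2)$. They also proved that the optimizers form a non-empty compact set for the cut distance $\delta_\square$, and that the conditioned graph is close to this set with probability tending to $1$. The parameters $(p,\tau)$ are called \emph{replica symmetric} if the optimizer is constant, and \emph{symmetry breaking} otherwise. For regular graphs $H$, the boundary between the two phases was found by Lubetzky and Zhao \cite{LZ15}.

\subsection{Theoretical results}
Our goal is a Bahadur--Rao theorem that remains true when the symmetry is broken. The results are the following.
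\begin{itemize}
\item For \emph{all} $H$, $p$ and $\tau$, we give an equivalent of $P_n$ as an integral over $n$ real variables, which stand for the degrees, and over a bounded number of other variables (Theorem \ref{thm:all}). It implies
$$-O(n)\leq \log P_n+n^2I_*\leq \tfrac12\,n\log n+O(n).$$
\item If the optimizer is unique and some finite-dimensional Hessians are invertible, then this integral can be replaced by a sum over block sizes, which we evaluate (Theorem \ref{thm:explicit}):
\begin{equation}\label{eq:main}
P_n=\frac{\Theta(n\mu_1,\dots,n\mu_{q-1})}{n^{(q+1)/2}}\;\E^{-n^2I_*+n\Lambda}\,(1+o(1)).
\end{equation}
Here $\mu_1,\dots,\mu_q$ are the masses of the blocks of the optimizer, $\Lambda$ is given by \eqref{eq:Lambda}, and $\Theta$ is a positive periodic function, which is not constant if $q\geq2$.
\end{itemize}
Thus the number of blocks can be read from the power of $n$. The constant factor of the classical theory becomes an oscillating one, because the block sizes have fluctuations of order $1$.

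\subsection{Applications}
In Section \ref{sec:regular} we take $H$ regular, for instance a triangle, and obtain unconditional statements.
\begin{itemize}
\item On the Lubetzky--Zhao boundary, $P_n$ contains an extra factor $\exp((c+o(1))\log^2n)$, created by a logarithmic number of exceptional vertices.
\item At the critical point of this boundary, $\log P_n=-n^2I_*+\frac14 n\log n+O(n)$.
\item Formula \eqref{eq:main} holds with $q=2$ just beyond the boundary, and also for any $\tau$ when $p$ is small enough.
\end{itemize}

\begin{remark}
The theory of nonlinear large deviations \cite{CD16,Eld18,Aug20} estimates $\log P_n$ with errors of the form $O(n^{2-c})$. In the symmetry-breaking phase, the closest work is that of Lim, Im, Kim, Nam and Yang \cite{LIKNY26}. They identify the optimizer near the boundary for regular $H$, and deduce $\log P_n$ up to $o(n^2)$.

We shall need the fact that optimizers are step functions. For the related problem with hard constraints, this is proved for stars in \cite{KRRS17}, and the preprint \cite{ARW26} states such a result for almost all constraints. Section \ref{sec:prelim} contains a short direct argument for upper tails.
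\end{remark}

\subsection{Discussion on the hypotheses and on the method}
Theorem \ref{thm:all} has no hypothesis, but we do not evaluate its integral in general. Formula \eqref{eq:main} requires non-degeneracy, and the first two applications show that it is false otherwise. We expect its hypotheses to hold for almost all $(p,\tau)$, but we do not prove this.

Several ingredients come from elsewhere. The ordering of maximizers is the lattice argument of \cite{Top78}. Tilting by a quadratic function is borrowed from \cite{CETT05}. Approximate mean-field equations appear in \cite{CDe10,EG18}, and signed subgraph counts in \cite{Jan94}. Our bounds on characteristic functions follow the conditioning strategy of \cite{GK16,SS22}. Finally, the general plan (loop equations at fixed block sizes, then a sum that produces a theta function) is the one used for multi-cut matrix models \cite{BDE00,BG24}.

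\section{Preliminaries}\label{sec:prelim}

We write $\sigma(x)=1/(1+\E^{-x})$ and $\logit=\sigma^{-1}$. The rows of a graphon are $W_x=W(x,\cdot)$, and its degrees are $d_W(x)=\int W_x$. The counting lemma (with bounded vertex weights) and the weak regularity lemma are used freely \cite{Lov12}.

\subsection{The potential of a vertex}
Given $W$ and functions $u,u':[0,1]\to[0,1]$, set
\begin{align*}
T(u)&=\sum_{i\in V(H)}\int\prod_{k\sim i}u(x_k)\prod_{kl\in E(H-i)}W(x_k,x_l)\,dx,\\
D(u,u')&=\sum_{(i,j):\,i\sim j}\int\prod_{k\sim i,\,k\neq j}u(x_k)\prod_{k\sim j,\,k\neq i}u'(x_k)\prod_{kl\in E(H-i-j)}W(x_k,x_l)\,dx,
\end{align*}
and $D_W(x,y)=D(W_x,W_y)$. The differential of $t$ at $W$ is $f\mapsto\frac12\iint D_Wf$, and the gradient of $T$ is $T'(u)(y)=D(u,W_y)$. The second derivative $T''(u)$ is a bounded kernel. As $H$ has a vertex of degree at least $2$,
\begin{equation}\label{eq:positive}
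T''(u)\geq c>0\quad\text{pointwise, whenever }W\geq p\text{ and }u\geq p.
\end{equation}

\begin{lemma}\label{lem:EL}
If $W$ is an optimizer, then $t(W)=\tau$ and there is $\beta>0$ such that
\begin{equation}\label{eq:EL}
\logit W=\logit p+\beta D_W.
\end{equation}
Moreover, almost every row of $W$ is a global maximizer of $V(u)=\beta T(u)-\int J(u)$.
\end{lemma}

\begin{proof}
Comparison with $\max(W,p)$ gives $W\geq p$. Comparison with $(1-\eps)W+\eps p$ gives $t(W)=\tau$, and shows that $I_*$ is strictly increasing in $\tau$. If a graphon $U$ satisfies $\iint D_W(U-W)>0$, then $W+\eps(U-W)$ satisfies the constraint for small $\eps$, so $I(U)\geq I(W)$ by convexity. The graphon $U=1$ is of this kind. By Lagrange duality for convex problems, $W$ minimizes $I(U)-\frac\beta2\iint D_WU$ for some $\beta\geq0$. This is \eqref{eq:EL}, and $\beta>0$ since $W\neq p$. In particular $W$ is bounded away from $0$ and $1$.

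Let $S$ have measure $\eps$, and replace $W(x,y)$ and $W(y,x)$ by $u(y)$ for $x\in S$, $y\notin S$. This changes $t$ by $O(\eps)$, and $\beta t-I$ by $\int_S(V(u)-V(W_x))\,dx+O(\eps^2)$. Restore $t=\tau$ by adding a constant $O(\eps)$ on $S^c\times S^c$; by \eqref{eq:EL}, this changes $\beta t-I$ by $O(\eps^2)$. Hence $\int_S(V(u)-V(W_x))\,dx\leq O(\eps^2)$ for all $S$. It remains to let $u$ run over a countable dense set.
\end{proof}

\subsection{Types}
The global maximizers of $V$ will be called the \emph{types} of $W$.

\begin{lemma}\label{lem:types}
An optimizer has finitely many types, and they are totally ordered. At each of them, every null vector of the Hessian of $V$ has a constant sign.
\end{lemma}

\begin{proof}
A type satisfies $u=\sigma(\logit p+\beta T'(u))\geq p$. For two types, \eqref{eq:positive} gives
$$V(u\vee u')+V(u\wedge u')-V(u)-V(u')\geq\beta c\int(u-u')_+\int(u'-u)_+ ,$$
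so $u$ and $u'$ are comparable. The fixed point equation then yields
\begin{equation}\label{eq:lip}
\|u-u'\|_\infty\leq C\|u-u'\|_1=C\,\Big|\int u-\int u'\Big|.
\end{equation}
Thus the set of types is compact in $L^\infty$, and it is parametrized by the degree $\int u$.

The Hessian $\beta T''(u)[f,f]-\int f^2/(u(1-u))$ is non-positive. If $f$ changes sign, it increases strictly when $f$ is replaced by $|f|$. This proves the last assertion, and shows that the Hessian is negative definite on $\{\int f=0\}$. Consider now, near a type, the system
\begin{equation}\label{eq:curve}
u=\sigma(\logit p+\beta T'(u)+\gamma),\qquad \int u=h,
\end{equation}
with unknowns $(u,\gamma)$. Its linearization is injective, hence invertible on $L^2\times\R$ by the Fredholm alternative. It is also invertible on $L^\infty\times\R$, because its kernel is bounded. So the nearby solutions form an analytic curve $(u_h,\gamma(h))$, and $\frac{d}{dh}V(u_h)=-\gamma(h)$. If the type is not isolated, then $\gamma\equiv0$ and all the $u_h$ are types. The degrees of the non-isolated types therefore form an open and compact subset of $\R$, which must be empty.
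\end{proof}

So an optimizer is a step function, whose blocks are the level sets of $d_W$. We denote its types by $u_1,\dots,u_q$, their distinct degrees by $h^*_a$, and their \emph{masses} by $\mu_a=|\{x:W_x=u_a\}|$. \emph{Some masses may be zero.} For all $a,b$ we set
$$D_{ab}=D(u_a,u_b),\qquad W_{ab}=\sigma(\logit p+\beta D_{ab}),\qquad\chi_{ab}=W_{ab}(1-W_{ab}).$$
If $\bar u$ is the average of $u$ over the blocks, then $V(u)\leq V(\bar u)-2\|u-\bar u\|_2^2$. Hence near-maximizers of $V$ are close to types in $L^2$. Similarly, by strong convexity of $J$,
\begin{equation}\label{eq:strong}
\|U_k-W\|_\square\to0\ \text{ and }\ I(U_k)\to I(W)\quad\Longrightarrow\quad\|U_k-W\|_2\to0.
\end{equation}

\begin{definition}\label{def:noncritical}
An optimizer is \emph{non-critical} if:
\begin{enumerate}
\item the Hessian of $V$ is non-degenerate at every type;
\item the Hessian of $\beta t-I$ in the entries $W_{ab}$ with $\mu_a\mu_b>0$ is non-degenerate on the hyperplane $dt=0$.
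\end{enumerate}
\end{definition}
Both Hessians are always non-positive. Both conditions concern finite matrices, since $T''(u_a)$ is constant on the blocks.

\begin{lemma}\label{lem:uniform}
Let $W_k$ be optimizers for parameters $p_k\to p$, converging to $W$ in cut norm. Then $W$ is an optimizer, and the types of $W_k$ approach those of $W$ in $L^2$. Near each type of $W$ there are boundedly many of them, and eventually at most one if the Hessian of $V$ is non-degenerate there. In particular, for given $(H,p,\tau)$, all optimizers have at most $Q$ types, for some finite $Q$.
\end{lemma}

\begin{proof}
The graphon $W$ is an optimizer because $I$ is lower semi-continuous and depends continuously on $p$, uniformly over graphons. By \eqref{eq:strong} the convergence holds in $L^2$. So $\beta_k\to\beta$ by \eqref{eq:EL}, and $V_k\to V$ uniformly. This gives the convergence of the types.

Let $u^k\to u_a$ be types of $W_k$. The linearizations of \eqref{eq:curve} at $u^k$ have bounded kernels that converge in $L^2$. Their inverses are thus bounded uniformly in $k$, on $L^2$ and then on $L^\infty$. Hence the functions $\gamma_k$ are holomorphic and uniformly bounded on a fixed disc around $h_a^*$. Their Taylor coefficients at $\int u^k$ converge to those of $\gamma$ at $h_a^*$, and $\gamma\not\equiv0$. By \eqref{eq:lip}, the types of $W_k$ near $u_a$ give distinct zeros of $\gamma_k$, so Hurwitz's theorem bounds their number. The zero of $\gamma$ is simple in the non-degenerate case. The last assertion follows by compactness.
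\end{proof}

\subsection{The degrees of the conditioned graph}
For a graph $G$ on $[n]$, we write $d_i=\deg(i)/n$, $t(G)=X_n/n^{\downarrow v}$ and $Y=n^2(t(G)-\tau)$. The indicator of a pair $e$ is $G_e$. We set $\partial_ef=f|_{G_e=1}-f|_{G_e=0}$ and $Y_e=\partial_eY$.

\begin{proposition}\label{prop:localization}
Let $W$ be an optimizer and $\delta>0$. For small $\eta>0$, there is $c>0$ such that, for large $n$,
$$\proba\Big[Y\geq0,\ \delta_\square(G,W)<\eta,\ \max_i\min_a|d_i-h_a^*|>\delta\Big]\leq\E^{-cn}P_n.$$
\end{proposition}

\begin{proof}
It suffices to treat the vertex $n$. Let $G^\circ$ be the graph induced on $[n-1]$, let $Y^\circ$ be the value of $Y$ when the vertex $n$ is made isolated, and let $\cU_\eta=\{\delta_\square(G^\circ,W)\leq\eta\}$. We fix a small $\eps$, and then a much smaller $\eta$. For each graph in $\cU_{3\eta}$, we choose a partition of $[n-1]$ that nearly realizes its distance to $W$.

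We first claim that, for $y-y'=O(n)$,
\begin{equation}\label{eq:ratio}
\proba[\cU_{2\eta},\,Y^\circ\geq y]\leq\E^{\beta(y'-y)+O(\eps n)}\,\proba[\cU_{3\eta},\,Y^\circ\geq y'].
\end{equation}
Fix a block $a$ of positive mass, and call a pair $e$ \emph{marked} if $|\partial_eY^\circ-D_{aa}|\leq\eps$. This property does not depend on $G_e$. On $\cU_{3\eta}$, the mean square of $\partial_eY^\circ-D_W(e)$ is small: it expands into densities of simple graphs, and the counting lemma applies. Up to a small proportion, the marked pairs are thus those lying in the blocks where $D_{bc}=D_{aa}$, and there $W_{bc}=W_{aa}$. So the numbers $N_1$ and $N_0$ of marked edges and marked non-edges are within factors $\E^{\pm\eps}$ of $\alpha n^2W_{aa}$ and $\alpha n^2(1-W_{aa})$, for a constant $\alpha>0$. By \eqref{eq:EL}, for a marked non-edge $e$,
$$\frac{\proba[G^\circ]}{N_0(G^\circ)}=\E^{\beta D_{aa}+O(\eps)}\,\frac{\proba[G^\circ+e]}{N_1(G^\circ+e)}.$$
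Sum this identity over $e$ and over an event. The probability of the event is at most $\E^{\beta D_{aa}+O(\eps)}$ times that of the set of graphs obtained from it by adding a marked edge. It is also at most $\E^{-\beta D_{aa}+O(\eps)}$ times that of the set obtained by removing one. Each such step changes $Y^\circ$ by $\pm D_{aa}+O(\eps)$, and $O(n)$ steps give \eqref{eq:ratio}.

The row of the vertex $n$ is independent of $G^\circ$. On $\cU_{3\eta}$, its densities in the blocks are within $\eps$ of a given step function $u$ with probability $\exp(-n\int J(u)+O(\sqrt\eps\, n))$. In this case, $Y=Y^\circ+nT(u)+O(\eps n)$. We apply \eqref{eq:ratio} with $y=-nT(u)-C\eps n$ and $y'=-nT(u_a)+C\eps n$. The contribution of $u$ to the probability in the statement is then at most
$$\exp\big(n(V(u)-V(u_a))+O(\sqrt\eps\, n)\big)\,P_n.$$
If $\int u$ is at distance $\delta/2$ or more from all the $h^*_b$, then $V(u)-V(u_a)\leq-c(\delta)<0$. We conclude by summing over a finite $\eps$-net.
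\end{proof}

\section{Equivalents of the upper tail}\label{sec:main}

\subsection{Estimates with prescribed degrees}
Given a graphon $U$, a bounded function $h$ (the \emph{labels}) and $w\in\R^{Q^2}$, we set
$$L(U)=\Big(\iint h(x)^kh(y)^lU(x,y)\Big)_{0\leq k,l<Q},\qquad \cP(U)=\int\psi(d_U-h)+\kappa\,|L(U)-w|^2.$$
The same formulas apply to graphs and matrices on $[n]$ with labels $h\in\R^n$. They also apply to kernels on $(\R,\rho)$ with $h(x)=x$, where $\rho$ is a probability measure. We denote by $\rho_h$ the empirical measure of $h\in\R^n$.

Fix an optimizer $W^*$, with multiplier $\beta^*$, and let $w^*=L(W^*)$ for the labels $d_{W^*}$. We use two penalties.
\begin{itemize}
\item \emph{Gaussian case.} $W^*$ is arbitrary, $\psi(x)=\pi x^2$, $\kappa=\pi$ and $K_a=[h_a^*-\delta,h_a^*+\delta]$.
\item \emph{Flat case.} $W^*$ is the unique optimizer up to relabelling, and it is non-critical. We take $\kappa=0$ and $K_a=\{h_a^*\}$. The function $\psi\geq0$ is smooth and vanishes exactly on $[-\delta_0,\delta_0]$, where $3\delta_0$ is smaller than the gaps between the $h_a^*$.
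\end{itemize}
Let $\Omega_\delta(W^*)$ be the set of pairs $(\rho,w)$ such that $\rho$ is carried by $K=\bigcup_aK_a$, $|\rho(K_a)-\mu_a|\leq\delta$ for all $a$, and $|w-w^*|\leq\delta$.

\begin{proposition}\label{prop:key}
Let $\delta$ be small enough. For $(\rho,w)\in\Omega_\delta(W^*)$, consider the Lagrange equations for minimizing $I+\cP$ on $(K,\rho)$ under the constraint $t=\tau$. They have a unique solution $(W,\beta)$ uniformly close to $(W^*,\beta^*)$. Set $\Phi(\rho,w)=I(W)+\cP(W)$. There are bounded functions $\Phi_1$ and $\Phi_0$, independent of $n$, such that
$$R_n(h,w):=\esper\big[\E^{-n^2\cP(G)}\mathbf 1_{Y\geq0}\big]=\frac{1+o(1)}n\,\exp\big((-n^2\Phi+n\Phi_1+\Phi_0)(\rho_h,w)\big),$$
uniformly for $(\rho_h,w)\in\Omega_\delta(W^*)$. In the flat case, the three functions are analytic in the masses $\rho(K_a)$. Finally, for any symmetric matrix $U\in[0,1]^{n\times n}$ with $t(U)=\tau+O(1/n)$,
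\begin{equation}\label{eq:jensen}
I_*\leq\Phi(\rho_h,w)\leq I(U)+\cP(U)+O(1/n).
\end{equation}
\end{proposition}

The proof occupies Sections \ref{sec:laplace} and \ref{sec:llt}. It computes $\Phi_1$ and $\Phi_0$ from $W$ by finitely many integrations and inversions of linear operators. We first draw the consequences.

\subsection{Deviations at an arbitrary level}

\begin{theorem}\label{thm:all}
For all $H$, $p$ and $\tau$, there is a finite union $\Omega$ of sets $\Omega_\delta(W^*)$ of the Gaussian case such that
$$P_n=(1+o(1))\;n^{\frac n2+Q^2-1}\int_{(\rho_h,w)\in\Omega}\exp\big((-n^2\Phi+n\Phi_1+\Phi_0)(\rho_h,w)\big)\,dh\,dw .$$
On overlaps, one may use the functions attached to any of these sets. In particular,
$$-O(n)\leq\log P_n+n^2I_*\leq\tfrac12\,n\log n+O(n).$$
\end{theorem}

\begin{proof}
For each $G$, the function $n^{n/2+Q^2}\E^{-n^2\cP(G)}$ is a probability density in $(h,w)$. It describes $h_i$ as $d_i$ plus a Gaussian noise of order $n^{-1/2}$, and then $w$ as $L(G)$ plus a Gaussian noise of order $n^{-1}$. Hence $n^{n/2+Q^2}R_n/P_n$ is the density of $(h,w)$ conditionally on $Y\geq0$.

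For each optimizer, take $\delta$ from Proposition \ref{prop:key}. Then take $\eta$ from Proposition \ref{prop:localization} applied with $\delta/2$. We also take $\eta$ so small that, on the $\eta$-ball, the masses and the vector $L(G)$ computed with the labels $d_i$ are within $\delta/2$ of $\mu$ and $w^*$. Finitely many such balls cover the set of optimizers, and the conditioned graph lies in one of them with probability $1-o(1)$. Therefore $(\rho_h,w)\in\Omega$ with conditional probability $1-o(1)$, and the formula follows from Proposition \ref{prop:key}.

The upper bound comes from $\Phi\geq I_*$. For the lower bound, let $U$ be one of the chosen optimizers, with masses rounded to multiples of $1/n$. Restrict the integral to $|h_i-d_U(i)|\leq n^{-1/2}$ and $|w-L(U)|\leq n^{-1/2}$, and use \eqref{eq:jensen}.
\end{proof}

\subsection{Deviations at a non-critical level}
We need some notation to state the term of order $n$.
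\begin{itemize}
\item $A_a$ is the $q\times q$ matrix with entries $\beta\,\chi_{ab}\,T''(u_a)(b,c)\,\mu_c$.
\item $\theta_{abc}$ is the sum, over the ordered triangles of $H$, of the density in $W$ of $H$ deprived of these three edges, the three vertices being rooted in the blocks $a,b,c$.
\item $t_{ij}$ is the integral that defines $t(W)$, with the variables $x_i$ and $x_j$ identified.
\end{itemize}

\begin{theorem}\label{thm:explicit}
Assume that the optimizer is unique up to relabelling and non-critical, with $q$ types. Then, for small $\delta$, and with the functions of the flat case,
\begin{equation}\label{eq:sum}
P_n=\frac{1+o(1)}n\sum_{\|\nn/n-\mu\|_\infty\leq\delta}\binom{n}{n_1,\dots,n_q}\exp\big((-n^2\Phi+n\Phi_1+\Phi_0)(\nn/n)\big).
\end{equation}
Assume moreover that all the $\mu_a$ are positive, and that $\Phi''(\mu)$ is positive definite in the first $q-1$ masses. Then \eqref{eq:main} holds, with
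$$\Theta(x)=\frac{\E^{\Phi_0(\mu)}}{\sqrt{(2\pi)^{q-1}\mu_1\cdots\mu_q}}\sum_{k\in\Z^{q-1}}\E^{-\frac12\Phi''(\mu)[k-x,\,k-x]+\langle g,\,k-x\rangle},$$
where $g_a=\partial_a\Phi_1(\mu)+\log(\mu_q/\mu_a)$, and with
\begin{multline}\label{eq:Lambda}
\Lambda=-\sum_a\mu_a\log\mu_a+\frac12\sum_a\mu_a\big(J(W_{aa})-\log\det(1-A_a)-\tr A_a\big)\\
+\beta\sum_{\{i,j\}\subset V(H)}(\tau-t_{ij})+\frac{\beta^2}{12}\sum_{a,b,c}\mu_a\mu_b\mu_c\,\theta_{abc}^2\,\chi_{ab}\chi_{bc}\chi_{ca}.
\end{multline}
\end{theorem}

\begin{proof}
For every $G$, the sum of $\E^{-n^2\cP(G)}=\prod_i\E^{-n\psi(d_i-h_i)}$ over $h\in K^n$ is at most $(1+q\E^{-cn})^n=1+o(1)$. By Proposition \ref{prop:localization}, with conditional probability $1-o(1)$, one of its terms equals $1$ and has masses within $\delta$ of $\mu$. So $P_n$ is equivalent to the sum of $R_n$ over the labellings with such masses, which is \eqref{eq:sum}.

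The function $\Phi$ attains its minimum $I_*$ at $\mu$. Stirling's formula, a Taylor expansion in $\nn-n\mu$ and dominated convergence give \eqref{eq:main} with $\Lambda=\Phi_1(\mu)-\sum_a\mu_a\log\mu_a$. The value of $\Phi_1(\mu)$ is computed in Section \ref{subsec:first}.
\end{proof}

\begin{remark}
The Fourier coefficients of $\Theta$ are values of the Fourier transform of a Gaussian function, so none of them vanishes. If $q=2$ and $\mu_1$ is irrational, then $\Theta(n\mu_1)$ has no limit. In this case $P_n$ has no equivalent of the form $Cn^{\alpha}\E^{-n^2I_*+n\Lambda}$.
\end{remark}

\section{Expansion of the Laplace transform}\label{sec:laplace}

\subsection{The saddle point}\label{subsec:saddle}
For $\beta$ near $\beta^*$ and a large constant $B$, we set
$$\cE(U)=\beta(t(U)-\tau)-B(t(U)-\tau)^2-\cP(U),\qquad Z_n(\beta)=\esper\big[\E^{n^2\cE(G)}\big].$$

\begin{lemma}\label{lem:stable}
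Take $h=d_{W^*}$, $w=w^*$ and $\beta=\beta^*$. In both cases, for $B$ large enough:
\begin{enumerate}
\item $u_a$ is the only maximizer of $V(u)-\psi(\int u-h_a^*)$, and the Hessian there is negative definite;
\item the Hessian of $\cE-I$ at $W^*$ is negative definite on the kernels that are constant on the blocks;
\item $W^*$ is the only maximizer of $\cE-I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma \ref{lem:types} in the Gaussian case, and from Definition \ref{def:noncritical} in the flat case.

For (2), it suffices to check negativity on the hyperplane $dt=0$. This is Definition \ref{def:noncritical} in the flat case. In the Gaussian case, it holds because $L$ is injective on block kernels, by Vandermonde's determinant.

For (3), recall that graphons with a marked finite partition form a compact space for the cut distance. Let $U_B$ be a maximizer. As $B\to\infty$, any limit point satisfies $t=\tau$ and $I+\cP\leq I_*$, so it is an optimizer with $\cP=0$. It equals $W^*$. Indeed, in the Gaussian case its degrees determine its blocks and $L$ determines its entries, and in the flat case we use uniqueness. By \eqref{eq:strong}, $U_B\to W^*$ in $L^2$.

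As in Lemma \ref{lem:EL}, $\logit U_B=\logit p+\beta_BD_{U_B}+r_B$. Here $\beta_B=\beta^*-2B(t(U_B)-\tau)$, and the contribution $r_B$ of the penalty is bounded and tends to $0$ in $L^2$. Hence $\beta_B\to\beta^*$. Again as in Lemma \ref{lem:EL}, almost every row of $U_B$ in the block $a$ maximizes
$$\beta_BT_{U_B}(u)-\int J(u)-\psi\Big(\int u-h_a^*\Big)+\int r_{B,a}\,u,$$
with $r_{B,a}$ bounded and tending to $0$ in $L^2$. By (1), all the maximizers of this functional tend to $u_a$ in $L^2$. Subtract the fixed point equations of two of them. Their difference is fixed by an operator which converges, in Hilbert--Schmidt norm, to an operator without the eigenvalue $1$. So the maximizer is unique for large $B$, and $U_B$ is constant on the blocks. Finally, (2) for one value of $B$ provides a neighbourhood of $W^*$, among block graphons, in which $W^*$ is the only maximizer for all larger $B$.
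\end{proof}

We now fix $B$, and choose $\delta$ afterwards. Write $d\cE(f)=\frac12\iint\nabla\cE\cdot f$, and consider on $(K,\rho)$ the equation
\begin{equation}\label{eq:saddle}
W=\sigma(\logit p+\nabla\cE(W)).
\end{equation}
With $\chi=W(1-W)$, the derivative of its right-hand side has the form
\begin{multline*}
\cA f(x,y)=\chi(x,y)\Big[\int M_x(y,z)f(x,z)\,\rho(dz)+\int M_y(x,z)f(y,z)\,\rho(dz)\\
+\iint N(x,y,z,z')f(z,z')\,\rho(dz)\rho(dz')\Big].
\end{multline*}
Let $\cA_x$ be the operator with kernel $\chi(x,y)M_x(y,z)\rho(dz)$.

For $\lambda\in[0,1]$, the operators $1-\lambda\cA_x$ and $1-\lambda\cA$ have uniformly bounded inverses on $L^\infty$. It suffices to check this at $W^*$, where the kernels are constant on the blocks and $M_a=\beta^*T''(u_a)-\psi''(0)$. The Hessians in (1) and (2) stay negative definite under convex combination with their entropic part. So (1) gives the claim for $\cA_x$, the blocks of mass zero contributing rows of the identity matrix. To solve $f-\lambda\cA f=g$, we first find the integrals of $f$ over pairs of blocks, using (2). We then find the integrals of each $f(x,\cdot)$ over the blocks, using (1). These determine $\cA f$, hence $f$.

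By the implicit function theorem, \eqref{eq:saddle} has a unique solution $W=W_\beta$ near $W^*$ when $(\rho,w)\in\Omega_\delta(W^*)$ and $|\beta-\beta^*|\leq\sqrt\delta$. It is continuous on $K^2$, and analytic in $\beta$ and in the masses. By (2), the derivative $s^2=\frac{d}{d\beta}t(W_\beta)$ is bounded below by a positive constant. So exactly one value of $\beta$ gives $t(W_\beta)=\tau$, and this is the solution in Proposition \ref{prop:key}. In this section, $\beta$ remains free.

\subsection{Concentration}
Take $\rho=\rho_h$. Let $\B$ be the law of the graph with independent edges of probabilities $W_{ij}=W(h_i,h_j)$, and let $\xi=G-W$. We define $\cN(G)=\cE(G)-n^{-2}\log\frac{d\B}{d\proba}(G)$, and let $\Q_\lambda$ be the probability measure proportional to $\E^{\lambda n^2\cN}\,\B$. Then
\begin{equation}\label{eq:interp}
\log Z_n(\beta)=n^2\int_0^1\esper_\lambda[\cN]\,d\lambda.
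\end{equation}
For a bounded set $S$ of pairs spanning the vertex set $V(S)$, Leibniz's rule gives
\begin{equation}\label{eq:deriv}
\partial_SY=O(n^{2-|V(S)|}),\qquad n^2\partial_S\cE=O(n^{2-|V(S)|}).
\end{equation}
Under $\Q_\lambda$, the conditional probability of the edge $e$ given all the others is
$$\Pi_e=\sigma\big((1-\lambda)\logit W_e+\lambda(\logit p+n^2\partial_e\cE)\big),$$
and for any function $f$,
\begin{equation}\label{eq:ibp}
\esper_\lambda[(G_e-\Pi_e)f]=\esper_\lambda[\Pi_e(1-\Pi_e)\,\partial_ef].
\end{equation}
A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$. A property is \emph{typical} if it fails with negligible probability. All estimates below are uniform in $(h,w,\beta,\lambda)$.

\begin{lemma}\label{lem:stein}
Suppose that $f_e=O(1)$ and $\partial_{e'}f_e=O(1/|S|)$ for $e,e'\in S$. Then $\cS=\sum_{e\in S}f_e(G_e-\Pi_e)$ satisfies $\|\cS\|_k=O_k(|S|^{1/2})$ for all $k$.
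\end{lemma}

\begin{proof}
By \eqref{eq:deriv}, $\partial_e\cS=O(1)$ for $e\in S$. Hence \eqref{eq:ibp} gives
$$\esper_\lambda[\cS^{2k}]\leq C|S|\,\esper_\lambda[(|\cS|+1)^{2k-2}]+C\,\esper_\lambda[(|\cS|+1)^{2k-1}],$$
and we conclude with H\"older's inequality.
\end{proof}

A \emph{rooted density} is the density, with bounded vertex weights, of a fixed graph in which at most two non-adjacent vertices have prescribed images.

\begin{lemma}\label{lem:concentration}
Typically, $\|\Pi-W\|_\infty=O(n^{-1/3})$, and all rooted densities in $\xi$ of a given graph with at least one edge are $O(n^{-1/3})$.
\end{lemma}

\begin{proof}
Let $\eps>0$. We first show that typically $\|\Pi-W\|_\infty\leq\eps$, provided that $\delta$ is small. Every graph is close in cut norm to its average over a bounded partition that refines the classes $\{i:h_i\in K_a\}$. There are $\E^{O(n)}$ such averages $U$. Each of them has $\B$-probability at most $\exp(-n^2I_W(U)+o(n^2))$, where $I_W$ is defined as $I$ with $W$ in place of $p$. By Lemma \ref{lem:stable}(3), the only maximizer of $\lambda(\cE-I)-(1-\lambda)I_{W^*}$ is $W^*$. Bounding the normalizing constant from below by Jensen's inequality, we see that $\|\xi\|_\square$ is as small as we wish, with probability $1-\E^{-cn^2}$.

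Condition now on such a graph deprived of two vertices $i$ and $j$. Then $t-\tau$, $L-w$ and the average of $|\psi'(d_k-h_k)|$ are small. Up to a factor $\E^{\eps'n}$, with $\eps'$ as small as we wish, the two rows are therefore independent and uniform given their densities in the classes. For a vertex of class $a$, these densities $u$ have weight
$$\exp\Big(n\lambda\Big(V(u)-\psi\Big(\int u-h_a^*\Big)\Big)-n(1-\lambda)\,\mathrm{KL}(u\,\|\,u_a)\Big),$$
where $\mathrm{KL}$ is the integrated relative entropy of Bernoulli laws. By Lemma \ref{lem:stable}(1) and hypergeometric tail bounds, with probability $1-\E^{-cn}$, the numbers of neighbours and of common neighbours of $i$ and $j$ in each class are close to their means under $\B$. The counting lemma then shows that $\Pi_{ij}$ is close to $W_{ij}$.

Next, consider a rooted density in which each edge carries either $G$ or $\Pi$. Choose an edge carrying $G$, fix all the vertices except one of its non-root endpoints, and apply Lemma \ref{lem:stein} to the sum over this endpoint. Typically, replacing $G$ by $\Pi$ on this edge costs $O(n^{-1/3})$. So $G$ and $\Pi$ have the same rooted densities up to $O(n^{-1/3})$. With \eqref{eq:saddle}, this gives
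$$\logit\Pi-\logit W=\lambda\big(\nabla\cE(\Pi)-\nabla\cE(W)\big)+O(n^{-1/3}).$$
Diagonal entries only contribute $O(1/n)$ to the right-hand side, so we may choose those of $\Pi$ to satisfy this equation too. Thus $(1-\lambda\cA)(\Pi-W)=O(\|\Pi-W\|_\infty^2+n^{-1/3})$. Taking $\eps$ small gives the first assertion, and the second follows by multilinearity.
\end{proof}

In the flat case, $\cP$ vanishes on typical graphs and near them. In both cases, we may therefore treat $\cE$ as a polynomial of bounded degree.

\subsection{Loop equations}
Given a graph $F$ without isolated vertices and a continuous function $\varphi$ on $K^{V(F)}$, define the signed count
$$\Sigma(F,\varphi)=n^{-|V(F)|}\sum_{\iota:V(F)\hookrightarrow[n]}\varphi(h\circ\iota)\prod_{e\in E(F)}\xi_{\iota(e)}.$$

\begin{lemma}\label{lem:loop}
For every $k$, one has $\esper_\lambda[\Sigma(F,\varphi)]=\sum_{j<k}c_j(F,\varphi)\,n^{-j}+O(\|\varphi\|_\infty n^{-k})$. The coefficients are bounded functions of $(\rho,w,\beta,\lambda)$. They are analytic in $\beta$ and, in the flat case, in the masses. If $F$ is not empty, then $c_0=0$.
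\end{lemma}

\begin{proof}
We start with the a priori bound
\begin{equation}\label{eq:apriori}
\esper_\lambda[\xi^F]=O(n^{-|V(F)|/6}),\qquad\xi^F=\prod_{e\in E(F)}\xi_e,
\end{equation}
for a copy of $F$ in $[n]$. Condition on the pairs outside $F$. The conditional density with respect to $\B$ is proportional to $\exp(\sum_{\emptyset\neq S\subset E(F)}b_S\,\xi^S)$. Typically $b_S=O(n^{-|V(S)|/6})$: this follows from Lemma \ref{lem:concentration} if $|S|=1$, and from \eqref{eq:deriv} otherwise. When the exponential is expanded, only the families of sets $S$ that cover $E(F)$ contribute, whence \eqref{eq:apriori}.

Choose an edge $e$ of $F$, and write $\esper_\lambda[\xi^F]=\esper_\lambda[\xi^{F-e}(\Pi_e-W_e)]$. By \eqref{eq:saddle}, $\logit\Pi_e-\logit W_e$ is a deterministic $O(1/n)$ term plus a combination of signed counts rooted at the endpoints of $e$. These are typically $O(n^{-1/3})$, so we can Taylor expand $\sigma$ with a remainder $O(n^{-k})$. We multiply out, using $\xi^2=\chi+(1-2W)\xi$, and sum over the copies of $F$. This expresses $\esper_\lambda[\Sigma(F,\varphi)]$ as a finite sum of terms $n^{-j}\esper_\lambda[\Sigma(F',\varphi')]$, where each coincidence of two summation vertices costs a factor $1/n$.

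In a term with $j=0$, the graph $F'$ is obtained by gluing a graph with at least one edge to $F-e$, along the endpoints of $e$, and by deleting isolated vertices. Then $|V(F')|>|V(F)|$, with two exceptions.
\begin{itemize}
\item Exactly one endpoint of $e$ is a leaf, and the glued graph is a single edge at the other endpoint $x$. Then $F'=F$, and $\varphi'$ is the image of $\varphi$ by the transpose of $\lambda\cA_x$, acting on the variable of the leaf.
\item Both endpoints are leaves, and the glued graph is a single edge. Then $F'=F$. Taking $\varphi$ symmetric in the two endpoints, $\varphi'$ is its image by the transpose of $\lambda\cA$.
\end{itemize}
We move these terms to the left-hand side and invert $1-\lambda\cA_x$ or $1-\lambda\cA$. On the right-hand side, each term now has a factor $1/n$ or more vertices than $F$.

The lemma follows by induction on $k$ and, for each $k$, by downward induction on $|V(F)|$. The latter starts from \eqref{eq:apriori}, which settles the graphs with $6k$ vertices or more.
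\end{proof}

The function $\cN$ is a combination of signed counts, whose weights have expansions in $1/n$. Its constant term is $(\cE-I)(W)+O(1/n)$. So \eqref{eq:interp} and Lemma \ref{lem:loop} give
\begin{equation}\label{eq:Z}
\log Z_n(\beta)=n^2F_2(\beta)+nF_1(\beta)+F_0(\beta)+O(1/n),\qquad F_2(\beta)=(\cE-I)(W_\beta).
\end{equation}
Note that $F_2'(\beta)=t(W_\beta)-\tau$ and $F_2''(\beta)=s^2$.

\subsection{The term of order $n$}\label{subsec:first}
We compute $F_1(\beta^*)$ in the flat case with masses $\mu$. We shall see in Section \ref{sec:llt} that it equals $\Phi_1(\mu)$. The constant term of $\cN$ contributes
$$\frac12\sum_a\mu_aJ(W_{aa})+\beta\sum_{\{i,j\}}(\tau-t_{ij}).$$
A single coincidence can erase $F-e$ only if $F$ has at most three vertices, so the induction gives $c_1=0$ for larger graphs. The weight of a single edge in $\cN$ is $O(1/n)$, by \eqref{eq:saddle}. Two kinds of terms of $n^2\cN$ remain.

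A triangle with vertices in the classes $a,b,c$ has coefficient $\beta\theta_{abc}/n$. The loop equation gives it the mean $\lambda\beta\theta_{abc}\chi_{ab}\chi_{bc}\chi_{ca}/n+O(n^{-2})$. Summing over the triangles and integrating in $\lambda$, we get the last term of \eqref{eq:Lambda}.

A path $\xi_{ij}\xi_{ik}$ has coefficient $M_a(b,c)/n$. If its mean is $C_a(b,c)/n+O(n^{-2})$, the loop equation reads $C_a=\lambda\chi M_a(\chi+\mu C_a)$, where $\chi$ and $\mu$ are the diagonal matrices $(\chi_{ab})_b$ and $(\mu_b)_b$. Each vertex of class $a$ therefore contributes
$$\frac12\int_0^1\tr\big(\lambda A_a^2(1-\lambda A_a)^{-1}\big)\,d\lambda=-\frac12\big(\log\det(1-A_a)+\tr A_a\big).$$
This gives \eqref{eq:Lambda}.

\section{A local limit theorem}\label{sec:llt}

We now choose $\beta$ so that $t(W_\beta)=\tau$, and we work under $\Q=\Q_1$. By \eqref{eq:Z},
\begin{equation}\label{eq:clt}
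\esper_\Q[\E^{zY/n}]=\frac{Z_n(\beta+z/n)}{Z_n(\beta)}=\exp\Big(F_1'(\beta)z+\frac{s^2z^2}2+o(1)\Big),\qquad z\in\R.
\end{equation}
So $Y/n$ is asymptotically Gaussian. To reach the scale $1$, we have to bound $\widehat Y(\zeta)=\esper_\Q[\E^{\I\zeta Y}]$.

\subsection{Small frequencies}

\begin{lemma}\label{lem:small}
There is $\zeta_0>0$ such that $|\widehat Y(\zeta)|\leq C/(n\zeta)^2$ for $0<|\zeta|\leq\zeta_0$.
\end{lemma}

\begin{proof}
For any function $f$, one has $\partial_e(f\E^{\I\zeta Y})=\E^{\I\zeta Y}(\omega_ef+\omega'_e\,\partial_ef)$, where
$$\omega_e=(\E^{\I\zeta Y_e}-1)\,\E^{-\I\zeta Y_eG_e},\qquad\omega_e'=\E^{\I\zeta Y_e(1-2G_e)}.$$
Let $\Xi=(\I\zeta n^2)^{-1}\sum_e\Pi_e(1-\Pi_e)\omega_e$. We have $0\leq Y_e\leq C$ and $\sum_eY_e\geq n^2t(G)$. So, for $\zeta_0$ small, $|\Xi|\geq c>0$ typically. Let $r$ be a bounded Lipschitz function of $\Xi$, equal to $1/\Xi$ when $|\Xi|\geq c$. By \eqref{eq:deriv}, $\partial_er=O(n^{-2})$.

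With $\cS=\sum_e(G_e-\Pi_e)$, define
$$\cD f=\frac1n\Big(\cS\,rf-\sum_e\Pi_e(1-\Pi_e)\,\omega'_e\,\partial_e(rf)\Big).$$
Summing \eqref{eq:ibp} over $e$ shows that $\I\zeta n\,\esper_\Q[f\E^{\I\zeta Y}]=\esper_\Q[(\cD f)\E^{\I\zeta Y}]$, up to a negligible error if $f$ is polynomially bounded. Now $\cD1=O((|\cS|+1)/n)$ and $\partial_e\cD1=O(1/n)$. Hence $\cD^21=O(1+\cS^2/n^2)$, which has bounded expectation by Lemma \ref{lem:stein}.
\end{proof}

\subsection{Large frequencies}
The increments $Y_e$ are close to values that may lie in a common lattice. We have to show that their fluctuations destroy this resonance.

\begin{lemma}\label{lem:anti}
Let $e_1,\dots,e_k$ be disjoint pairs, and $\eta=n^{-3/5}$. For every constant $C$, uniformly in the real numbers $z_1,\dots,z_k$,
$$p_k(C):=\Q\big[\,|Y_{e_l}-z_l|\leq C\eta\text{ for all }l\leq k\,\big]=O(n^{-k/20}).$$
\end{lemma}

\begin{proof}
Let $e_k=ij$. All the $\partial_{im}Y_{ij}$ lie between $0$ and $O(1/n)$. The sum $\sum_mG_{im}\partial_{im}Y_{ij}$ is at least the part of $Y_{ij}$ in which $i$ is the image of a vertex of degree $2$ or more. By Lemma \ref{lem:concentration}, typically $\sum_m\partial_{im}Y_{ij}\geq c>0$. On the other hand, $\sum_m|\partial_{im}Y_{e_l}|=O(1/n)$ for $l<k$.

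Let $f_0$ be smooth, bounded and increasing, with $f_0'\geq1$ on $[-C-1,C+1]$. Let $f_1\geq0$ be smooth, equal to $1$ on $[-C,C]$ and supported in $[-C-1,C+1]$. Apply \eqref{eq:ibp} to
$$f=f_0\Big(\frac{Y_{e_k}-z_k}\eta\Big)\prod_{l<k}f_1\Big(\frac{Y_{e_l}-z_l}\eta\Big),$$
and sum over the pairs $im$. Typically $|\sum_m(G_{im}-\Pi_{im})|\leq n^{11/20}$. Up to a negligible error, we obtain
$$\frac c\eta\,p_k(C)\leq O\Big(n^{11/20}+\frac1{n\eta}\Big)\,p_{k-1}(C+2),$$
and we conclude by induction on $k$.
\end{proof}

\begin{lemma}\label{lem:large}
For every $\zeta_1$, $\widehat Y(\zeta)$ is negligible, uniformly for $\zeta_0\leq|\zeta|\leq\zeta_1$.
\end{lemma}

\begin{proof}
Fix a set $S$ of pairs, with $|S|\asymp n^{13/10}$ and with maximal degree $O(n^{3/10})$. Call $e\in S$ \emph{resonant} if $Y_e$ is within $\eta$ of $\frac{2\pi}\zeta\Z$. If half of $S$ is resonant, then so is a positive proportion of the $k$-tuples of disjoint pairs of $S$. By Lemma \ref{lem:anti} and Markov's inequality, this has probability $O(n^{-k/20})$ for every $k$.

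Condition on the pairs outside $S$. We may assume that this configuration has a typical completion. As functions of $(G_e)_{e\in S}$, and up to additive constants,
$$Y=\sum_{e\in S}y_eG_e+r',\qquad n^2\cE=\sum_{e\in S}l_eG_e+r.$$
Here $y_e$ and $l_e$ are the values of $Y_e$ and $n^2\partial_e\cE$ at the typical completion. By \eqref{eq:deriv}, $\partial_er$ and $\partial_er'$ are $O(n^{-7/10})$. Let $\B'$ be the product measure with log-odds $\logit p+l_e$, and center $r$ and $r'$ under $\B'$. By the bounded differences inequality, they are sub-Gaussian at the scale $n^{-1/20}$.

Since $\esper_{\B'}[\E^r]\geq1$, the conditional characteristic function is bounded by
$$\Big|\esper_{\B'}\Big[\E^{\I\zeta\sum y_eG_e}\,\E^{r+\I\zeta r'}\Big]\Big|.$$
Replace the second exponential by its Taylor polynomial of order $k$, with an error $O(n^{-k/20})$. We obtain polynomially many monomials of bounded degree in the $G_e$, with polynomially bounded coefficients. For each monomial, the expectation factorizes. Every non-resonant pair that does not occur in it gives a factor at most $1-c\eta^2$. So this expectation is at most $\exp(-cn^{1/10})$.
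\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Set $\gamma_0=(2\pi s^2)^{-1/2}\exp(-F_1'(\beta)^2/2s^2)$. Let $f$ be a continuous integrable function with compactly supported Fourier transform. Fourier inversion, \eqref{eq:clt} and Lemmas \ref{lem:small} and \ref{lem:large} give
$$n\,\esper_\Q[f(Y)]=\gamma_0\int f+o(1),\qquad\sup_y\,n\,|\esper_\Q[f(Y-y)]|=O(1).$$
By the usual approximation argument \cite[Chapter 10]{Bre68}, the same holds for indicators of bounded intervals.

The graphs with $t(G)\geq\tau+\beta/2B$ contribute at most $\E^{-n^2(I_*+c)}$ to $R_n$, with $c>0$ independent of $\delta$. This can be ignored, since $\Phi$ is close to $I_*$ for small $\delta$. The other graphs contribute
$$Z_n(\beta)\;\esper_\Q\Big[\E^{-\beta Y+BY^2/n^2}\,\mathbf 1_{0\leq Y<\beta n^2/2B}\Big]=Z_n(\beta)\,\frac{\gamma_0+o(1)}{\beta n},$$
the integrand being dominated by $\E^{-\beta Y/2}$. By \eqref{eq:Z}, this is the required formula, with $\Phi=-F_2$, $\Phi_1=F_1$ and $\Phi_0=F_0+\log(\gamma_0/\beta)$.

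In \eqref{eq:jensen}, the first inequality holds because $t(W)=\tau$. For the second, Jensen's inequality under the product measure with means $U$ gives $\log Z_n\geq n^2(\cE-I)(U)-O(n)$. \qed

\section{Regular subgraphs}\label{sec:regular}

Let $H$ be $\Delta$-regular with $\Delta\geq2$, write $\tau=r^\ell$, and set
$$\Gamma(y)=J(y)-J(r)-\frac{J'(r)}{\Delta r^{\Delta-1}}\,(y^\Delta-r^\Delta).$$
Finner's inequality \cite{Fin92} states that $t(U)\leq(\iint U^\Delta)^{\ell/\Delta}$, with equality only if $U$ has rank one. It gives
\begin{equation}\label{eq:finner}
I(U)\geq\frac12J(r)+\frac12\iint\Gamma(U)\qquad\text{if }t(U)\geq\tau.
\end{equation}
By \cite{LZ15}, the constant $r$ is the unique optimizer if $\Gamma\geq0$, and it is not an optimizer otherwise.

As a function of $y^\Delta$, $J$ has a second derivative with the sign of $(1-y)^{-1}-(\Delta-1)J'(y)$. This expression decreases and then increases, with a non-degenerate minimum at $r_*=(\Delta-1)/\Delta$. On the boundary $p=p_c(r)$ of the region $\{\Gamma\geq0\}$, there are thus two possibilities. If $r\neq r_*$, then $\Gamma$ has exactly two zeros $r$ and $r'$, both of order $2$. If $r=r_*$, then its only zero is $r$, and it has order $4$.

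\begin{theorem}\label{thm:regular}
Fix $r\in(0,1)$.
\begin{enumerate}
\item If $r\neq r_*$ and $p=p_c(r)$, then there are constants $\Lambda$, $b$, $a>0$ and $C>0$ such that
$$P_n=\frac{C+o(1)}n\,\E^{-n^2I_*+n\Lambda}\sum_{k\geq0}\frac{n^k}{k!}\,\E^{-ak^2/2+bk}.$$
The sum is $\exp\big((1+o(1))\log^2n/2a\big)$.
\item If $r=r_*$ and $p=p_c(r)$, then $\log P_n=-n^2I_*+\frac14n\log n+O(n)$.
\item If $r\neq r_*$ and $p<p_c(r)$ is close enough to $p_c(r)$, then \eqref{eq:main} holds with $q=2$. For all but countably many such $p$, the factor $\Theta(n\mu_1)$ has no limit.
\item If $p$ is small enough, then \eqref{eq:main} holds with $q=2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) For the constant optimizer, $T(u)$ is proportional to $(\int u)^\Delta$. So the types are constant functions, and they are the zeros of $\Gamma$. Here they are $r$, of mass $1$, and $r'$, of mass $0$. The optimizer is non-critical, so \eqref{eq:sum} applies.

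Let $m$ be the mass given to the second type. The envelope theorem gives $\Phi'(0)=V(r)-V(r')=0$. At $m=0$, we have
$$J'(r')=J'(r)(r'/r)^{\Delta-1},\qquad J'(W_{22})=J'(r)(r'/r)^{2\Delta-2},$$
so $W_{22}\notin\{r,r'\}$. Then \eqref{eq:finner} gives $a=\Phi''(0)\geq\Gamma(W_{22})>0$. Only the terms with $n_2=k=O(\log n)$ matter in \eqref{eq:sum}. For these, $\binom nk\sim n^k/k!$, and a Taylor expansion gives the formula. The largest term is at $k\sim(\log n)/a$.

(2) We use Theorem \ref{thm:all}. Since $\Gamma(y)\asymp(y-r)^4$, inequality \eqref{eq:finner} gives
$$\Phi(\rho,w)-I_*\geq\int\big(c\,(d_W(x)-r)^4+\pi(d_W(x)-x)^2\big)\rho(dx)\geq c'\int(x-r)^4\rho(dx).$$
So the integral is at most $\E^{-n^2I_*}(Cn^{-1/4})^n$.

Conversely, take $|h_i-r|\leq n^{-1/4}$ and $|\frac1n\sum h_i-r|\leq n^{-1/2}$. This set has volume at least $n^{-n/4}$. Let $U_{ij}=r\,h_ih_j\,(\frac1n\sum_kh_k^\Delta)^{-2/\Delta}$. Then $t(U)=\tau$ and equality holds in \eqref{eq:finner}, so $I(U)=I_*+O(1/n)$. Besides, $d_U(i)=h_i+O(n^{-1/2})$. By \eqref{eq:jensen}, $\Phi=I_*+O(1/n)$ for $|w-L(U)|\leq n^{-1/2}$, which gives the lower bound.

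(3) It is proved in \cite{LIKNY26} that, for such $p$, the optimizer is unique and has exactly two blocks, and that the smaller mass tends to $0$ as $p\uparrow p_c(r)$. By Lemma \ref{lem:uniform}, this optimizer converges to the constant $r$ and has only two types, which are close to $r$ and $r'$. It is thus a perturbation of the solution of the Lagrange equations used in (1).

Three properties of that solution persist by continuity: the non-degeneracy of $V$ at the two types, the invertibility of the Jacobian of the Lagrange equations at fixed masses, and the inequality $\Phi''>0$. The second one is condition (2) of Definition \ref{def:noncritical}. So Theorem \ref{thm:explicit} applies. The mass solves $\Phi'=0$, so it is an analytic function of $p$. As it is not constant, it is rational for at most countably many $p$.

(4) Let $\omega=-\logit p\to\infty$, so that $J(x)=\omega x+O(1)$. Limit points of optimizers minimize $\iint U$ under $t(U)\geq\tau$. By Finner's inequality and its equality case, they are indicators of sets $S\times S$ with $|S|=r^{\Delta/2}$. The limit takes only the values $0$ and $1$, so the convergence holds in $L^1$.

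Some rows are thus close to $0$ and others to $\mathbf 1_S$. They have the same potential, and this determines the limit of $\beta/\omega$. We get, uniformly in $u$,
$$\frac{V(u)}\omega\to|S|^{1-\Delta}\Big(\int_Su\Big)^\Delta-\int u.$$
Hence every type is close to $0$ or to $\mathbf 1_S$. Moreover, $\beta D_{ab}/\omega$ tends to $\Delta$ if both types are close to $\mathbf 1_S$, and to $0$ otherwise. So all the $W_{ab}$ are within $\E^{-\omega/2}$ of $0$ or $1$. By the fixed point equation, two types with the same limit satisfy $\|u-u'\|_\infty\leq C\omega\E^{-\omega/2}\|u-u'\|_\infty$, so they coincide. Therefore $q=2$, and $V$ is non-degenerate since $\beta\chi_{ab}\to0$.

Finally, solve $t=\tau$ for the mass as an analytic function of the three entries $W_{ab}$, on the box of side $\E^{-\omega/2}$ that contains them. In these variables, the Hessian of $I$ has diagonal terms of order $1/\chi_{ab}\geq\E^{\omega/2}$. The other terms are $O(\omega+\log(1/\chi_{ab}))$, for the entries that they involve. So $I$ has a positive definite Hessian on the box. This gives the uniqueness of the optimizer, condition (2) of Definition \ref{def:noncritical} and $\Phi''>0$, and Theorem \ref{thm:explicit} applies.
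\end{proof}

\end{document}
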